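\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm,bm}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}

\title{Incoherent eigenvectors and universal spectra\\ for extremely sparse subsampled matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the spectral decomposition of a randomly subsampled $n\times n$ matrix of signs when the average number $d$ of entries kept per row is a large constant or grows arbitrarily slowly. The Erd\H{o}s--R\'enyi graph $G(n,d/n)$ is a special case. For constant $d$, we show that all but a small fraction of the eigenvectors are extended, with $\ell_q$ norms within a constant factor of the smallest possible value. Moreover, every bulk eigenvector has coefficients of order at most $n^{-1/2}\log^4 n$, divided by the distance from its eigenvalue to an explicit set of $n^{O(1/d)}$ points. Earlier bounds of order $n^{-1/2+o(1)}$ required $d\gg\sqrt{\log n}$. When $d\to\infty$ and $d=n^{o(1)}$, we also show that the local eigenvalue statistics at most energies are those of the Gaussian orthogonal ensemble, which was known for $d\ge n^{\eps}$.
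\end{abstract}

\section{Introduction}
Random subsampling is one of the simplest ways to make a spectral method cheaper. One keeps each coefficient of a symmetric matrix $M$ of dimension $n$ with probability $p$, and computes the eigenvectors of the resulting sparse matrix $S$ \cite{AM07}. Storage and matrix vector products then cost $d=np$ per row. One would like $d$ to be as small as possible, ideally independent of $n$.

El Karoui and d'Aspremont \cite{EA10} built a distributed eigenvector algorithm on this procedure and asked how far $p$ can be lowered. They treat $S$ as a small perturbation of an incoherent matrix, which in their analysis takes $d\gg\log^4n$. They also show that the normalized noise has diverging norm when $d\sim(\log n)^{1-\delta}$. In that regime perturbation theory no longer tells us what the eigenvectors of $S$ look like. They could remain incoherent (or \emph{delocalized}), or they could collapse onto a few coordinates. In this paper, we answer this question in the bulk of the spectrum, down to constant $d$.

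The two ends of the spectrum are now well understood. The leading eigenvectors of an incoherent low rank matrix can be estimated with bounded $d$, using a trimmed or a nonsymmetric operator in place of $S$ \cite{KMO10,BCN23}. The extreme eigenvalues of a very sparse random graph come from vertices of high degree, and their eigenvectors are localized \cite{KS03,HM23}. The bulk, which contains almost all the eigenvectors, has been harder to reach, even for the Erd\H{o}s--R\'enyi graph. Delocalization was proved for polylogarithmic $d$ in \cite{EKYY13}, for $d\ge C\log n$ in \cite{HKM19}, and for $d\gg\sqrt{\log n}$, away from zero, in \cite{ADK21}. Eigenvalue statistics were shown to be those of the Gaussian orthogonal ensemble (GOE) for $d\ge n^\eps$ in \cite{HLY15}. At constant degree, delocalization is known for random \emph{regular} graphs \cite{BHY19}, whose neighborhoods do not fluctuate. For Erd\H{o}s--R\'enyi graphs, extended states and GOE statistics at large constant degree were predicted in \cite{MF91}, and whether extended states on sparse disordered graphs fill a positive fraction of the vertices has been debated in physics \cite{DAKS14}. The rigorous results concern the limiting Galton--Watson tree. Its mean spectral measure has dense atoms \cite{Sal15} and, when $d>1$, a continuous part \cite{BSV17}. The tree has absolutely continuous spectrum when $d$ is large \cite{AB23}. Such information leads to equidistribution in a weak sense \cite{AS19}, but not to bounds of order $n^{-1/2}$ on the coefficients.

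We prove three results for an arbitrary matrix of signs $M$. Theorem~\ref{thm:sup} bounds the coefficients of every bulk eigenvector, and shows that only the eigenvalues of small graphs obstruct incoherence. Theorem~\ref{thm:lq} shows that at large constant $d$, most eigenvectors have $\ell_q$ norms of the optimal order. Theorem~\ref{thm:goe} gives GOE statistics at most energies as soon as $d\to\infty$. To our knowledge, all three are new for the Erd\H{o}s--R\'enyi graph.

The proofs start from a local semicircle law that holds for most coordinates instead of all of them. Giving up uniformity lets it reach spectral windows of width $O(1/n)$ at constant degree. We then recover uniformity by showing that the large coefficients of an eigenvector form small connected clusters. Several ingredients are borrowed. Induction on the spectral scale goes back to \cite{ESY09}, and typical vertices are separated from atypical ones in \cite{ADK21}. Gaussian representations of resolvent quadratic forms are used for heavy tailed matrices in \cite{BG13}. Our concentration argument is in the spirit of \cite{Cha07}, and the use of distances to spans follows \cite{RV08}. For eigenvalues, we combine the replacement method of \cite{TV11}, the idea that local graph moves imitate Dyson Brownian motion \cite{BHKY17}, and a theorem of \cite{LSY19}.

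\paragraph{Notation.} We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_q$ for the $\ell_q$ norm, and $\circ$ for the entrywise product. For $g\in\mathbb{C}^n$ we set $|g|_1=\frac1n\sum_x|g_x|$. The semicircle density is $\rho(E)=\sqrt{4-E^2}/(2\pi)$. Its Stieltjes transform $m(z)$ is the root of $m^2+zm+1=0$ in the upper half plane, and $|m|\le1$. We always write
\[
z=E+i\eta,\qquad N=n\eta,\qquad K=(\log d)^2 .
\]
Constants $c,C>0$ may change from line to line. Unless stated otherwise, they depend only on the parameter $\kappa$ below.

\section{Subsampling}
Let $M$ be a symmetric $n\times n$ matrix with entries $\pm1$, and let $A$ be the adjacency matrix of $G(n,p)$, with $p=d/n$. Discarding the diagonal, the subsampled matrix is $S=(M\circ A)/p$. We work with its multiple
\[
H=\frac{1}{\sqrt d}\,M\circ A ,
\]
with eigenvalues $\lambda_\alpha$ and orthonormal eigenvectors $v_\alpha$. Taking all signs positive gives the Erd\H{o}s--R\'enyi graph. A matrix with entries in $[-1,1]$ is brought to this form by the unbiased rounding of \cite{AM07}, and our results apply conditionally on the rounding.

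\begin{assumption}\label{as}
A number $\kappa\in(0,1)$ is fixed, and $d_0\le d\le n^{1/100}$, where $d_0$ is large enough in terms of $\kappa$.
\end{assumption}
This is assumed throughout. We call $\cI=[-2+\kappa,2-\kappa]$ the bulk.

\subsection{Resolvent approximations}
Let $G=(H-z)^{-1}$, and let $g=(G_{xx})_x$ be its diagonal. A superscript $(Y)$ means that the rows and columns in $Y$ are deleted from $H$; the missing coordinates of $g^{(Y)}$ are set to zero. Let $\xi_x$ be the $x$-th row of $H$ without its diagonal entry, and let $\Ex_x$ denote expectation over that row. We use the standard identities
\begin{equation}\label{eq:schur}
G_{xx}=\frac{-1}{z+\xi_x^TG^{(x)}\xi_x},\qquad
g_y-g^{(x)}_y=\frac{G_{xy}^2}{G_{xx}},\qquad
\sum_y|G_{xy}|^2=\frac{\im G_{xx}}{\eta}.
\end{equation}
The last two give the deterministic bound
\begin{equation}\label{eq:minor}
|g-g^{(x)}|_1\le 1/N .
\end{equation}
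All of this also holds for principal submatrices of $H$.

Let $c_0$ be the smaller of $1/36$ and $\frac18\inf\{\im m(z):E\in\cI,\ 0<\eta\le1\}$. Among vectors with coordinates in the closed upper half plane, let $U$ be the set of those with at least $n/2$ coordinates satisfying $\im g_x\ge2c_0$ and $|g_x|\le4$. Let $U_t$ be its closed $t$-neighborhood for $|\cdot|_1$. We call the vectors in $U_{c_0/4}$ \emph{regular}. By Markov's inequality, a regular vector has at least $n/4$ coordinates with $\im g_x\ge c_0$ and $|g_x|\le5$. Finally, with $[\,\cdot\,]$ the projection onto the disc of radius $K+1$, we set
\[
b(g)=\frac1n\sum_x\min\{1,(|g_x|-K)_+\},\qquad \bar m(g)=\frac1n\sum_x[g_x].
\]
Both are $1$-Lipschitz, and $\im\bar m(g)\ge c_0/4$ when $g$ is regular.

\begin{theorem}\label{thm:law}
Let $E\in\cI$ and $K^5\le N\le n$. Outside an event of probability at most $e^{-cK(1+N/d^2)}+\eps(z)$, we have
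\begin{equation}\label{eq:law}
\frac1n\sum_x\min\{1,|G_{xx}-m(z)|\}\le CK^2\big(d^{-1/2}+N^{-1/2}\big),
\end{equation}
and in particular $g\in U$. Here $\eps(z)=0$ if $N\ge d^2$, and $\int_\cI\eps(E+i\eta)\,dE\le d^3(\log n)/n$ in all cases.
\end{theorem}

\begin{proof}
We first show that, at a given $z$, it is unlikely that $g\in U$ and \eqref{eq:law} fails. The key elements are the estimates on one row in Theorem~\ref{thm:row} and the concentration bound in Theorem~\ref{thm:conc}.

\paragraph{Control of $\bm{b(g)}$.} Let $f_x(g)=\min\{1,(|g_x|-K)_+\}$. By \eqref{eq:schur}, $|G_{xx}|\le1/(\xi_x^T\im G^{(x)}\xi_x)$. So Theorem~\ref{thm:row}(a) with $t=K$ gives $\Ex_xf_x(g)\le Ce^{-cK}$ whenever $g^{(x)}$ is regular. Theorem~\ref{thm:conc}, applied to the set $U_{c_0/8}$ with $\delta=d^{-2}$, yields
\begin{equation}\label{eq:b}
\Prob\big(g\in U_{c_0/8},\ b(g)\ge2d^{-2}\big)\le(Cd^2e^{-cK})^{1+\lfloor N/(2d^2)\rfloor}\le e^{-cK(1+N/d^2)} .
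\end{equation}
The same bound holds for each $g^{(x)}$.

\paragraph{The self-consistent equation.} Now let $h(g)=-1/(z+\bar m(g))$ and $f_x(g)=\min\{1,|g_x-h(g)|\}$. The average of the $f_x$ is $C$-Lipschitz on regular vectors. Put $\beta_x=|\mu_x^TG^{(x)}\mu_x|$, where $\mu_x=\Ex\xi_x$, and let $B_x$ be the event
\[
\{\beta_x>1/d\}\cup\{g^{(x)}\in U_{c_0/8},\ b(g^{(x)})\ge2d^{-2}\}.
\]
If $g^{(x)}\in U_{c_0/8}$ and $B_x$ fails, then \eqref{eq:schur}, \eqref{eq:minor} and Theorem~\ref{thm:row}(b) give
\[
\Ex_xf_x(g)\le\theta:=CK(d^{-1/2}+N^{-1/2}).
\]
We apply Theorem~\ref{thm:conc} to $U$ with $\delta=2\theta$. Since $\theta N\ge K(1+N/d^2)$, and using \eqref{eq:b}, we get
\begin{equation}\label{eq:step}
\Prob\Big(g\in U,\ \frac1n\sum_xf_x(g)\ge4\theta\Big)\le e^{-cK(1+N/d^2)}+\frac{\sqrt d}{n}\sum_x\Prob(\beta_x>1/d).
\end{equation}
Suppose that $g\in U$ and that the average of the $f_x$ is below $4\theta$. Then $|h|\le4/c_0\le K$, so $|[g_x]-h|\le(2K+2)f_x$ and $|\bar m-h|\le CK\theta$. Hence
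\[
|\bar m-m|\,|\bar m-1/m|=|\bar m^2+z\bar m+1|=|z+\bar m|\,|\bar m-h|\le CK\theta .
\]
We have $\im(1/m)\le-8c_0$ and $\im\bar m\ge0$. So $|\bar m-m|$ and $|h-m|$ are at most $CK\theta$, and \eqref{eq:law} follows.

\paragraph{Induction on the scale.} For $\eta\in(1/2,1]$, we have $|G_{xx}|\le2$, and Jensen's inequality gives
\[
\im G_{xx}\ge\frac{\eta}{\deg(x)/d+E^2+\eta^2}\ge\frac1{18}\quad\text{if }\deg(x)\le4d .
\]
So $g\in U$ unless the degrees sum to more than $2nd$, which has probability at most $e^{-cnd}$. Next, halving $\eta$ changes $|G_{xx}|$ and $\im G_{xx}$ by a factor at most two, because $|\partial_\eta G_{xx}|\le\im G_{xx}/\eta$. If \eqref{eq:law} holds at $E+2i\eta$, then half of the coordinates are within $4c_0$ of $m$ there, so $g\in U$ at $E+i\eta$. It remains to sum \eqref{eq:step} over the scales $2^j\eta\le1$. The first terms sum to $e^{-cK(1+N/d^2)}$, with a smaller $c$. Call $\eps(z)$ the sum of the second terms. As $\|\mu_x\|^2\le d/n$, we have $\beta_x\le d/N$, so only the $O(\log d)$ scales with $N<d^2$ contribute. At each of them, the spectral theorem gives $\int_\cI\beta_x\,dE\le Cd(\log n)/n$, and we conclude by Markov's inequality.
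\end{proof}

For fixed $d$, this theorem reaches windows containing a bounded number of eigenvalues on average. It says nothing about a small fraction of the coordinates, to which we now turn.

\subsection{Incoherence of the eigenvectors}
Let $\cR_k$ be the set of numbers $\lambda/\sqrt d$, where $\lambda$ is an eigenvalue of a connected signed graph with at most $k$ vertices and at most one cycle. We call these numbers \emph{resonances}. There are at most $4^j$ trees on $j$ vertices up to isomorphism, and the signs on a tree can be removed by a diagonal conjugation. There are at most $j^2$ ways to add at most one signed edge. Hence
\[
|\cR_k|\le k^44^k\le20^k,\qquad 0\in\cR_k\subset\big[-\sqrt{2k/d},\sqrt{2k/d}\big].
\]
We put $k_*=\lfloor\log n/(8\log d)\rfloor$.

\begin{theorem}\label{thm:sup}
Let $k$ be an integer with $\max\{4,C(\log n)/d\}\le k\le k_*$. With probability $1-O(n^{-1/2})$, every unit eigenvector $v$ of $H$ with eigenvalue $\lambda\in\cI$ satisfies
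\[
\|v\|_\infty\le\frac{d^7k^4n^{12/k}}{\sqrt n\,\dist(\lambda,\cR_k)} .
\]
\end{theorem}
\begin{proof}
We use Theorem~\ref{thm:cluster} with $L=n^{3/k}$ and $\eta=L^8k^5d^{11}/n$. The lower bound on $k$ ensures that $L\le e^{c_1d}$. We take a union bound over all $x$, and over at most $5n$ points $E\in\cI$ with spacing at most $1/n$. With \eqref{eq:Omega}, the probability of failure is at most $20/n+n^{-1/2}$. Given $\lambda$, choose a point $E$ within $1/n$ of it, so that $\|(H-E)v\|\le\eta$. If $\dist(\lambda,\cR_k)\le2/n$, there is nothing to prove. Otherwise $\dist(E,\cR_k)\ge\dist(\lambda,\cR_k)/2$, and $\|v\|_\infty\le50dk\sqrt\eta/\dist(\lambda,\cR_k)$.
\end{proof}

When $d$ is fixed, we can take $k=\lceil C(\log n)/d\rceil$, and the bound becomes
\[
\|v\|_\infty\le\frac{C_d\log^4n}{\sqrt n\,\dist(\lambda,\cR_k)},\qquad |\cR_k|=O(n^{C/d}).
\]
When $\sqrt{\log n}\ll d\le n^{o(1)}$, we can take $k\to\infty$ with $k=o(d)$. The resonances then shrink to $\{0\}$, and we recover the bulk delocalization of \cite{ADK21}, with the same threshold $\sqrt{\log n}$.

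\subsection{Tightness}
The resonances cannot be removed. For fixed $d$, each finite tree appears as a connected component of $G(n,d/n)$ a number of times proportional to $n$. Each of its eigenvalues therefore has an eigenspace containing order $n$ orthogonal vectors of bounded support. These eigenvalues are dense in the real line \cite{Sal15}. So no interval of $\cI$ is free of localized eigenvectors, and a positive fraction of exceptions must be allowed in any statement about an arbitrary eigenbasis.

The factor $1/\dist(\lambda,\cR_k)$ also has a simple origin. Suppose that a small tree $Z$ is attached to the rest of the graph by a single edge $xy$, with $x\in Z$. The eigenvalue equation gives
\[
v|_Z=-H_{xy}\,v(y)\,(H_Z-\lambda)^{-1}e_x ,
\]
where $H_Z$ is the principal submatrix on $Z$ and $e_x$ is a coordinate vector. The right-hand side has simple poles, located at resonances.

\subsection{Optimal $\ell_q$ bounds}
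Any unit vector has $\|v\|_q\ge n^{1/q-1/2}$ for $q>2$. At constant degree, most eigenvectors attain this order with no logarithmic loss.

\begin{theorem}\label{thm:lq}
For $q>2$ and $\eps>0$, there are constants $d_0$ and $C$ with the following property. If $d_0\le d\le n^{1/100}$, then for any choice of orthonormal eigenbasis,
\[
\Ex\,\#\big\{\alpha:\ \|v_\alpha\|_q>d^C\,n^{1/q-1/2}\big\}\le\eps n .
\]
\end{theorem}
\begin{proof}
Choose $\kappa$ such that $\int_\cI\rho\ge1-\eps/2$, and let
\begin{equation}\label{eq:D}
\cD=\{E\in\cI:\ \dist(E,\cR_k)\ge40^{-k}/d\ \text{ for all }k\ge1\}.
\end{equation}
The set $\cI\setminus\cD$ has measure at most $2/d$. Let $\eta=d^3/n$. Since $\im G_{xx}\ge\im m-\min\{1,|G_{xx}-m|\}$, Theorem~\ref{thm:law} gives $\Ex\im\tr G/n\ge\pi\rho(E)-d^{-1/3}$ on $\cI$. Integrating over $\cD$, we get
\[
\Ex\,\frac1n\sum_\alpha\frac1\pi\int_\cD\frac{\eta\,dE}{(\lambda_\alpha-E)^2+\eta^2}\ge1-\frac\eps2-Cd^{-1/3}.
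\]
Each term of the sum is at most $1$, and at most $1/d$ if $\dist(\lambda_\alpha,\cD)>d\eta$. So the expected number of eigenvalues this far from $\cD$ is at most $(\eps/2+Cd^{-1/3})n$.

The other eigenvalues are covered by at most $n$ intervals $[E-2d\eta,E+2d\eta]$ with $E\in\cD$. Summing over the eigenvalues in one such interval,
\[
\sum_\alpha|v_\alpha(x)|^q\le\Big(\sum_\alpha v_\alpha(x)^2\Big)^{q/2}\le\big(4d\eta\,\im G_{xx}(E+2id\eta)\big)^{q/2}.
\]
We now sum over $x$ and over the intervals, and use Theorem~\ref{thm:mom}. This gives $\Ex\,1_\Omega\sum_\alpha\|v_\alpha\|_q^q\le d^Cn^{2-q/2}$, where the sum is over the covered eigenvalues and $\Prob(\Omega^c)\le n^{-1/2}$. Markov's inequality finishes the proof, after increasing $C$.
\end{proof}

For fixed $d$, the case $q=4$ says that the inverse participation ratio $\sum_xv(x)^4$ of most eigenvectors is $O(1/n)$. They are thus spread over a positive fraction of the vertices. If $d\to\infty$ and $d=n^{o(1)}$, we can let $q\to\infty$ and $\eps\to0$ slowly. Then, with probability tending to one, all but $o(n)$ eigenvectors satisfy $\|v\|_\infty\le n^{-1/2+o(1)}$.

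\subsection{Eigenvalues}
Let $\Xi_E$ be the point process with points $n\rho(E)(\lambda_\alpha-E)$. Let $\Xi$ be the $\mathrm{Sine}_1$ process, which is the bulk limit of the GOE, with unit intensity. We write $\Xi(h)$ for the sum of $h$ over the points of $\Xi$.

\begin{theorem}\label{thm:goe}
Suppose that $d\to\infty$ and $d=n^{o(1)}$. For every real continuous function $h$ with compact support,
\[
\int_{-2}^2\big|\Ex e^{i\Xi_E(h)}-\Ex e^{i\Xi(h)}\big|\,dE\longrightarrow0 .
\]
\end{theorem}

The idea is that adding a few random edges hardly changes the law of $H$. On the eigenvectors near $E$, which we know to be incoherent, these edges act like a GOE matrix.

We write $\cG$ for a GOE matrix with variance $1$ off the diagonal and $2$ on it, and we use the following result \cite[Th.~2.2]{LSY19}. Let $V'$ be a deterministic diagonal matrix of dimension $\ell\to\infty$ and of polynomially bounded norm. Suppose that $c\le\frac1\ell\im\tr(V'-u-i\eta)^{-1}\le C$ for $|u|\le a$ and $\eta_*\le\eta\le10$. Suppose also that, for a fixed $\sigma>0$,
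\[
\ell^{-1}\le\eta_*,\qquad a\le\ell^{-\sigma},\qquad \ell^\sigma\eta_*\le t\le\ell^{-\sigma}a^2 .
\]
Let $\rho_t$ be the density of the free convolution of the spectral measure of $V'$ with a semicircle of variance $t$. Then, uniformly for $|u|\le a/2$, the correlation functions of the eigenvalues of $V'+\sqrt{t/\ell}\,\cG$, centered at $u$ and multiplied by $\ell\rho_t(u)$, converge to those of $\Xi$ against smooth compactly supported functions.

\begin{proof}
As $\kappa$ is arbitrary, it is enough to integrate over the set $\cD$ in \eqref{eq:D}. Let $E$ be uniform on $\cD$ and independent of $H$. We set
\[
N_0=\lceil d^{1/100}\rceil,\quad N_1=N_0^3,\quad N_2=\lceil d^{10}\rceil,\quad y_\alpha=n(\lambda_\alpha-E),\quad G[w]=G(E+w/n),
\]
and $s(w)=\sum_\alpha(y_\alpha-w)^{-1}=\tr G[w]/n$. A quantity is \emph{negligible} if it is $O(d^{-D})$ for every $D$. For instance, $n^{-1/2}$ and $e^{-cK}$ are negligible. We write $X\prec Y$ if $X\le(\log d)^CY$ for large $n$.

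\paragraph{Control of the unperturbed matrix.} Let $\mathcal W=\{|\re w|\le N_2,\ N_0\le\im w\le N_2\}$. Let $\Gamma$ be the set of $x$ such that $|G_{xx}[w]|\le K$ at all points of $\mathcal W$ with integer coordinates. Let $J=\{\alpha:|y_\alpha|\le N_2\}$, $\ell=|J|$ and $V=\mathrm{diag}(y_\alpha)_{\alpha\in J}$. Let $\Psi$ be the matrix with columns $v_\alpha$, $\alpha\in J$, and let $\Psi'$ be obtained by setting its rows outside $\Gamma$ to zero. We claim that, with probability $1-o(1)$,
\begin{equation}\label{eq:good}
|\Gamma^c|\le nd^{-100},\quad\|\Psi-\Psi'\|\le d^{-50},\quad\|M\Psi\|\le nd^{-50},\quad\sup_{\mathcal W}|\im s-\pi\rho(E)|=o(1).
\end{equation}
There are polynomially many (in $d$) integer points in $\mathcal W$. By Theorem~\ref{thm:law}, applied with $\kappa/2$, the bound \eqref{eq:law} holds at all of them outside an event of negligible probability. With \eqref{eq:minor} and Theorem~\ref{thm:row}(a), this makes $\Prob(x\notin\Gamma)$ negligible, which gives the first bound. On $\mathcal W$ we have $\im G_{xx}[w]\le CN_2^2\im G_{xx}[i]$. So $\Ex\,1_\Omega1_{x\notin\Gamma}\sup_{\mathcal W}\im G_{xx}[w]$ is negligible, by Cauchy--Schwarz and Theorem~\ref{thm:mom} with $q=2$. This gives the second bound, since
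\[
\|\Psi-\Psi'\|^2\le\frac{2N_2}{n}\sum_{x\notin\Gamma}\im G_{xx}[iN_2].
\]
With \eqref{eq:law}, it also gives the fourth bound at the integer points, and Harnack's inequality extends it to $\mathcal W$. The third bound follows by averaging over $E$: we have $\sum_\alpha\|Mv_\alpha\|^2=n^2$, and each $\alpha$ lies in $J$ with probability $O(N_2/n)$.

From now on we fix a sequence of pairs $(H,E)$ satisfying \eqref{eq:good}. We may assume that $\rho(E)$ converges. Let $s_V(w)=\tr(V-w)^{-1}$. For $|\re w|\le N_2/2$,
\begin{equation}\label{eq:far}
0\le\im s(w)-\im s_V(w)\le\frac{8\im w}{N_2}\im s(iN_2)=O(\im w/N_2).
\end{equation}
So for such $w$, we have $\im s_V(w)=\pi\rho(E)+o(1)$ when $N_0\le\im w\le d^9$. Using Harnack's inequality, we also have $\im s_V(w)\asymp1$ when $N_0\le\im w\le CN_2$. In particular $\ell\asymp N_2$.

\paragraph{Adding edges.} Let $r=N_0^2\lceil d\rceil$. Draw $r$ independent uniform pairs $e=(a,b)$, and let $H'$ be obtained by adding $d^{-1/2}M_{ab}(e_ae_b^T+e_be_a^T)$ to $H$ for each of them. Without conditioning on $H$, the laws of $H'$ and $H$ differ by $o(1)$ in total variation. Indeed, the pairs are distinct new edges with probability $1-o(1)$, and $r$ is much smaller than the standard deviation of the number of edges. It is therefore enough to prove convergence to $\Xi$ for $H'$, conditionally on $(H,E)$. By \eqref{eq:good}, we may draw the $2r$ endpoints uniformly from $\Gamma$ instead.

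For $a\in\Gamma$, let $\phi_a=\sqrt n\,(v_\alpha(a))_{\alpha\in J}$ and $\gamma_a=\sum_{\alpha\notin J}nv_\alpha(a)^2/y_\alpha$. Let $W=|V-iN_1|$, and define the norm $\|B\|_*=\|W^{-1/2}BW^{-1/2}\|$. Comparing with $G_{aa}[iN_2]$ for the first two bounds below, and with $\sum_j\im G_{aa}[i2^jN_1]$ for the third, we get
\begin{equation}\label{eq:weights}
|\gamma_a|\le CK,\qquad\sum_{\alpha\notin J}\frac{nv_\alpha(a)^2}{y_\alpha^2}\le\frac{2K}{N_2},\qquad\phi_a^TW^{-1}\phi_a\prec1 .
\end{equation}
In the same way, $\tr W^{-1}\prec1$. For independent uniform $a,b\in\Gamma$, \eqref{eq:good} gives, in spectral norm,
\begin{equation}\label{eq:moments}
\Ex\phi_a\phi_a^T=\id+O(d^{-100}),\qquad\Ex M_{ab}\phi_a\phi_b^T=O(d^{-50}).
\end{equation}
To each pair $e=(a,b)$ we attach the two $\ell\times\ell$ matrices
\[
D_e=\frac{\sqrt d\,M_{ab}(\phi_a\phi_b^T+\phi_b\phi_a^T)-\gamma_b\phi_a\phi_a^T-\gamma_a\phi_b\phi_b^T}{d-\gamma_a\gamma_b},\qquad
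D'_e=\sqrt{\frac2d}\,\cG_e-\frac{2\bar\gamma}{d}\id ,
\]
where $\bar\gamma=\Ex\gamma_a$ and the $\cG_e$ are independent GOE matrices. Let $D_e^0=d^{-1/2}M_{ab}(\phi_a\phi_b^T+\phi_b\phi_a^T)$. From \eqref{eq:weights} and \eqref{eq:moments},
\begin{equation}\label{eq:match}
\|D_e\|_*\prec d^{-1/2},\qquad\|D_e-D_e^0\|_*\prec d^{-1},\qquad\|\Ex D_e-\Ex D_e'\|_*\prec d^{-3/2}.
\end{equation}
Moreover, the mixed second moments of the entries of $D_e^0$ and of $\sqrt{2/d}\,\cG_e$ agree up to $O(d^{-100})$. Bounding the spectral norm by the Frobenius norm, we also have $\Ex\|\cG_e\|_*^3\le C(\tr W^{-1})^3\prec1$.

\paragraph{Control of the perturbed resolvent.} Let $B$ be a sum over some of the pairs $e$, each contributing either $D_e$ or $D'_e$. We have $\|W^{-1}\|\le1/N_1$. By the bounds above, the mean and the matrix variance of $W^{-1/2}BW^{-1/2}$ therefore have norm $\prec r/(dN_1)\le2/N_0$. We apply the matrix Bernstein inequality to the $D_e$, and the bound for matrix Gaussian series to the $\cG_e$ \cite{Tro12}. They show that $\Prob(\|B\|_*>1/4)$ is negligible.

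Now let $B$ be any symmetric matrix with $\|B\|_*\le1/2$, and let $R(w)=(V+B-w)^{-1}$. Since $(V-iN_1)W^{-1}$ is unitary, $R_0=R(iN_1)$ satisfies $\|W^{1/2}R_0W^{1/2}\|\le2$. From
\[
R(w)=R_0+(w-iN_1)R_0^2+(w-iN_1)^2R_0R(w)R_0 ,
\]
we get, uniformly for $w$ in compact subsets of the upper half plane,
\begin{equation}\label{eq:R}
\|W^{1/2}R(w)W^{1/2}\|=O(N_1).
\end{equation}

\paragraph{Removing the distant eigenvalues.} Let $\Phi$ be the $\ell\times2r$ matrix whose columns are the $\phi_a$ at the $2r$ endpoints. Let $F(w)$ be the $2r\times2r$ matrix indexed by these endpoints, with entries $\sum_{\alpha\notin J}nv_\alpha(a)v_\alpha(b)/(y_\alpha-w)$, and let $F_0=\mathrm{diag}(\gamma_a)$. Let $\cJ$ be block diagonal, with one block $d^{-1/2}M_{ab}\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ per pair. We set
\[
\cT(w)=(\cJ^{-1}+F(w))^{-1},\qquad\cT_0=(\cJ^{-1}+F_0)^{-1},
\]
so that $\Phi\cT_0\Phi^T=D:=\sum_eD_e$. Two applications of $\det(\id+XY)=\det(\id+YX)$ give
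\begin{equation}\label{eq:det}
\det\big(n(H'-E)-w\big)=\prod_{\alpha\notin J}(y_\alpha-w)\cdot\det\big(\id+\cJ F(w)\big)\cdot\det\big(V+\Phi\cT(w)\Phi^T-w\big).
\end{equation}
By \eqref{eq:weights}, the entries of $F(w)-F(0)$ are $O(K/N_2)$ on compact sets, and each off-diagonal entry of $F(0)$ has second moment $O(K/N_2)$. So with probability $1-o(1)$, we have $\|F(w)-F_0\|\le d^{-3}$ and $\|\cT(w)-\cT_0\|=O(d^{-4})$, as well as $\|D\|_*\le1/4$. Taking $B=D$ in \eqref{eq:R} then gives $\|\Phi^TR(w)\Phi\|\prec rN_1$.

Replacing $F(w)$ by $F_0$ and $\cT(w)$ by $\cT_0$ in \eqref{eq:det} multiplies the right-hand side by determinants of size $2r$. These differ from $1$ by amounts $\prec rd^{-3}$ and $\prec r^2N_1d^{-4}$, both of which tend to zero. We take logarithmic derivatives, using Cauchy's formula and \eqref{eq:far}. With $s'$ defined for $H'$ as $s$ is for $H$, we obtain
\begin{equation}\label{eq:reduce}
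\im s'(w)-\im\tr(V+D-w)^{-1}\longrightarrow0\quad\text{in probability, for each fixed }w.
\end{equation}

\paragraph{Comparison with the GOE.} Fix finitely many real numbers $t_j$ and points $w_j$ in the upper half plane, and let
\[
f(B)=\exp\Big(i\sum_jt_j\im\tr(V+B-w_j)^{-1}\Big).
\]
On $\|B\|_*\le1/2$, by \eqref{eq:R} and $\tr W^{-1}\prec1$, the first three derivatives of $f$ are $\prec N_1^6$ as multilinear forms for $\|\cdot\|_*$. We replace the $D_e$ by the $D'_e$ one at a time. At each step, the sum of the other terms is independent of the one being replaced, and has norm at most $1/4$ outside an event of negligible probability. We expand $f$ to second order around that sum. The cubic bound on the remainder also holds for increments of norm above $1/4$, because $|f|=1$. By \eqref{eq:match} and the agreement of second moments, one step changes $\Ex f$ by an amount $\prec N_1^6(d^{-3/2}+\ell^4d^{-100})$. The total change is $\prec N_0^{20}d^{-1/2}$, so
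\begin{equation}\label{eq:lind}
\Ex f(D)-\Ex f\big(\sqrt T\,\cG-T\bar\gamma\,\id\big)\longrightarrow0,\qquad T=2r/d\asymp N_0^2 .
\end{equation}
We now apply the quoted result with $V'=(V-T\bar\gamma)/\ell$, $t=T/\ell$, $\eta_*=N_0/\ell$ and $a=\ell^{-1/4}$. Its hypotheses hold by the estimates following \eqref{eq:far}. By \cite{Bia97}, $\pi t\rho_t(u)$ is the infimum of the $\eta>0$ such that $\frac t\ell\im\tr(V'-u'-i\eta)^{-1}\le\eta$, for some $u'$ within $\sqrt t$ of $u$. The same estimates then give $\rho_t(u)=\rho(E)+o(1)$ for $|u|\le a/2$.

The process $\Xi$ is determined by its correlation functions. Hence the eigenvalues of $V-T\bar\gamma+\sqrt T\cG$, multiplied by $\rho(E)$, converge in law to $\Xi$. Their expected number in any unit interval within $\ell^{3/4}/3$ of the origin is bounded. So the imaginary part of the trace of the resolvent at $w=i$ is tight. By \eqref{eq:reduce} and \eqref{eq:lind}, so is $\im s'(i)$. Finally, a continuous function with compact support can be approximated, in the norm $\sup_y(1+y^2)|\cdot|$, by finite linear combinations of the functions $\im(y-w)^{-1}$. To see this, convolve it with a Poisson kernel and take Riemann sums. So \eqref{eq:reduce} and \eqref{eq:lind} transfer the convergence to $H'$.
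\end{proof}

\section{Conclusion}
We have described the bulk of a subsampled matrix of signs far below the sampling rate $(\log n)/n$ at which spectral norm bounds on the noise break down.
\begin{enumerate}\itemsep0ex
\item With a large constant number of entries per row, most eigenvectors are incoherent, with $\ell_q$ norms of the optimal order.
\item A bulk eigenvector can have a large coefficient only if its eigenvalue is close to an eigenvalue of a small graph.
\item As soon as the number of entries per row diverges, the eigenvalue statistics at most energies are those of the GOE.
\end{enumerate}
These are statements about the subsampled matrix itself, and they do not improve the averaging estimator of \cite{EA10}. We have not made $d_0$ explicit, so the smallest degree at which extended states appear remains unknown. Our proof of GOE statistics needs $d\to\infty$, and it allows a set of exceptional energies of vanishing measure. The case of fixed $d$ is left open.

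\appendix
\renewcommand{\theequation}{\Alph{section}-\arabic{equation}}
\renewcommand{\thetheorem}{\Alph{section}-\arabic{theorem}}
\renewcommand{\thesubsection}{\Alph{section}-\arabic{subsection}}
\setcounter{equation}{0}
\setcounter{theorem}{0}

\section{Appendix}
\subsection{On a single row}
Here $G$ is the resolvent at $z$ of a fixed real symmetric matrix indexed by a subset of $\{1,\dots,n\}$, and $g$ is its diagonal, extended by zero. The vector $\xi$ has independent coordinates on that subset. Each equals $\pm d^{-1/2}$, with a prescribed sign, with probability $p$, and equals $0$ otherwise. We write $\mu=\Ex\xi$ and $\beta=|\mu^TG\mu|$. Note that $\im G$ is a real positive definite matrix of norm at most $1/\eta$.

\begin{theorem}\label{thm:row}
Let $N\ge1$.

(a) If $g$ is regular and $1\le t\le d$, then $\Prob(\xi^T(\im G)\xi\le1/t)\le C(e^{-ct}+e^{-cN})$.

(b) If $b(g)\le2d^{-2}$, then $\Ex\min\{1,|\xi^TG\xi-\bar m(g)|\}\le CK(d^{-1/2}+N^{-1/2})+C\beta$.
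\end{theorem}
\begin{proof}
(a) Let $\zeta$ be a centered Gaussian vector with covariance $\im G$, and let $\chi(u)=(1-||u|-2|)_+$. This function is $1$-Lipschitz and supported on $1\le|u|\le3$. We have $|1-p+pe^{i\theta}|\le e^{-p(1-p)(1-\cos\theta)}$, and $1-\cos(u\sqrt{t/d})\ge c\chi(u)t/d$. Therefore
\[
\Ex e^{-t\,\xi^T(\im G)\xi/2}=\Ex_\zeta\Ex_\xi e^{i\sqrt t\,\zeta^T\xi}\le\Ex e^{-ctX},\qquad X=\frac1n\sum_j\chi(\zeta_j).
\]
Regularity gives $\Ex X\ge c$. As a function of a standard Gaussian vector, $X$ is $N^{-1/2}$-Lipschitz. So $\Prob(X<\Ex X/2)\le e^{-cN}$, and Markov's inequality gives the claim.

(b) At most $2n/d^2$ indices have $|G_{jj}|>K+1$. Let $\xi'$ and $\mu'$ be obtained from $\xi$ and $\mu$ by setting these coordinates to zero. Then $\xi=\xi'$ with probability at least $1-2/d$. Since $\|\mu\|^2\le d/n$ and $\|\mu-\mu'\|^2\le2/(nd)$,
\[
|\mu'^TG\mu'|\le\beta+3/N .
\]
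The vector $\zeta=\xi'-\mu'$ has independent centered coordinates of variance at most $1/n$. Using $G^*G=\im G/\eta$, we get
\[
\Ex|\zeta^TG\mu'|^2\le\frac{\|G\mu'\|^2}{n}\le\frac{\beta+3/N}{N},\qquad
\Ex\Big|\sum_{j\ne l}\zeta_j\zeta_lG_{jl}\Big|^2\le\frac{2(K+1)}{N}.
\]
Finally, $\sum_j\zeta_j^2G_{jj}$ has mean $\bar m(g)+O(K/d^2+Kp)$ and variance at most $(K+1)^2/d$. Adding these contributions proves (b).
\end{proof}

\subsection{On averages over rows}
The usual martingale bounds are useful only for $N\gg\sqrt n$. The next result works for bounded $N$, because it compares an average with a conditional expectation.

\begin{theorem}\label{thm:conc}
Let $\mathcal U$ be a set of vectors, and let $\mathcal U'$ be its closed $(c_0/8)$-neighborhood. Let $f_x$ be functions with values in $[0,1]$ whose average $F=\frac1n\sum_xf_x$ is $\Lambda$-Lipschitz on $\mathcal U'$. Let $B_x$ be events determined by $H^{(x)}$. Suppose that $\Ex_xf_x(g)\le\theta$ whenever $g^{(x)}\in\mathcal U'$ and $B_x$ fails. If $\delta\ge2\theta$ and $\delta/\Lambda+2/N\le c_0/8$, then
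\[
\Prob\big(g\in\mathcal U,\ F(g)\ge2\delta\big)\le\Big(\frac\theta\delta\Big)^{1+\lfloor\delta N/(2\Lambda)\rfloor}+\frac{2}{\delta n}\sum_x\Prob(B_x).
\]
The same holds for principal submatrices of $H$, with $g^{(x)}=g$ when $x$ has already been deleted.
\end{theorem}
\begin{proof}
Let $\mathcal A_j$ be the closed $(j/N)$-neighborhood of $\{g\in\mathcal U:F(g)\ge2\delta\}$, and let $p_j=\Prob(g\in\mathcal A_j)$. For $j\le\delta N/\Lambda$, we have $F\ge\delta$ on $\mathcal A_j$, and $\mathcal A_{j+1}\subset\mathcal U'$. Using \eqref{eq:minor} twice,
\[
\delta p_j\le\frac1n\sum_x\Ex\big[1_{g\in\mathcal A_j}f_x(g)\big]
\le\frac1n\sum_x\Ex\big[1_{g^{(x)}\in\mathcal A_{j+1}}\Ex_xf_x(g)\big]
\le\theta p_{j+2}+\frac1n\sum_x\Prob(B_x).
\]
We iterate this over the even values of $j$.
\end{proof}

\subsection{On clusters of large coefficients}
The number of trees on $j$ of the $n$ vertices that contain a given vertex, multiplied by $p^{j-1}$, is
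\begin{equation}\label{eq:trees}
\binom{n-1}{j-1}j^{j-2}p^{j-1}\le(ed)^j .
\end{equation}
Let $\Omega$ be the event that every connected set of at most $k_*$ vertices spans at most one cycle. Counting trees with two additional edges,
\begin{equation}\label{eq:Omega}
\Prob(\Omega^c)\le\sum_{j\le k_*}n(ed)^jj^4p^2\le n^{-1/2}.
\end{equation}

\begin{theorem}\label{thm:cluster}
There is a constant $c_1>0$ such that the following holds. Let $E\in\cI$, $4\le k\le k_*$, $1\le L\le e^{c_1d}$ and $N\ge L^8k^5d^{11}$, and fix a vertex $x$. With probability at least $1-4L^{-k}$, either $\Omega$ fails, or every real unit vector $v$ with $\|(H-E)v\|\le\eta$ satisfies
\begin{equation}\label{eq:cluster}
|v(x)|\le\frac{25dk\sqrt\eta}{\dist(E,\cR_k)} .
\end{equation}
\end{theorem}
\begin{proof}
Since $\dist(E,\cR_k)\le2$, we may assume that $\eta\le1$. By Theorem~\ref{thm:law}, $g\in U$ with probability at least $1-L^{-k}$. On that event, $g^{(Y)}$ is regular for every set $Y$ of size $k$, by \eqref{eq:minor}. Call a vertex $y$ \emph{large} for $v$ if $|v(y)|>8\sqrt{d\eta}$.

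\paragraph{A fixed set of large vertices.} Fix a set $Y$ of size $k$, and condition on $H^{(Y)}$, with $g^{(Y)}$ regular. For $y\in Y$, let $\xi'_y$ be the restriction of the $y$-th row to $Y^c$. Put
\[
B=(\im G^{(Y)})^{1/2},\qquad a_y=B\xi'_y .
\]
The vectors $a_y$ are independent of one another, and of the edges inside $Y$. We have $\|B\|\le\eta^{-1/2}$ and $\|B(H^{(Y)}-E)\|\le\eta^{1/2}$. So restricting $(H-E)v$ to $Y^c$ and multiplying by $B$ gives
\[
\Big\|\sum_{y\in Y}v(y)a_y\Big\|\le2\sqrt\eta .
\]
If all vertices of $Y$ are large for some $v$, we conclude that
\begin{equation}\label{eq:degenerate}
\text{each $a_y$ lies within $\tfrac14d^{-1/2}$ of the span of the others.}
\end{equation}
This event no longer involves $v$, and we now bound its probability.

By Theorem~\ref{thm:row}(a), $\Prob(\|a_y\|<d^{-1/2})\le\theta_1:=C(e^{-cd}+e^{-cN})$. Next, $\|\Ex\xi'_y\xi_y'^T\|\le2d/n$. So for a fixed orthogonal projection $P$ of rank at most $k$, we have $\Ex\|Pa_y\|^2\le2kd/N$. With $\tau=1/(8k\sqrt d)$, this gives
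\[
\Prob(\|Pa_y\|>\tau)\le\theta_2:=128k^3d^2/N .
\]
We build a set $X\subset Y$, starting from $X_0=\{y:\|a_y\|<d^{-1/2}\}$. Suppose there are distinct $y,y'\notin X$ such that the projection of $a_y$ on the span of $\{a_j:j\in X\cup\{y'\}\}$ has norm above $\tau$. We then add both to $X$, and repeat.

Assume that at least two indices remain outside $X$ when this stops. Project the remaining vectors orthogonally to the span of $\{a_j:j\in X\}$. The projections have norm at least $\frac78d^{-1/2}$. After normalization, their inner products are at most $1/(7k)$ in absolute value, so their Gram matrix has no eigenvalue below $6/7$. Each remaining vector is then at distance at least $\frac78\sqrt{6/7}\,d^{-1/2}$ from the span of all the others, which contradicts \eqref{eq:degenerate}.

Thus \eqref{eq:degenerate} implies that $|X_0|\ge k/2$, or that the construction makes at least $k/8$ steps. We take a union bound over the value of $X_0$ and the sequence of pairs. Each step involves a fresh vector $a_y$, so it has conditional probability at most $\theta_2$. The probability of \eqref{eq:degenerate} is therefore at most
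\[
2^k\big[\theta_1^{k/2}+(k^2\theta_2)^{k/8}\big].
\]

\paragraph{Connected sets.} We sum this bound over the trees with $k$ vertices that contain $x$, using \eqref{eq:trees}. The probability that $g\in U$ and that, for some $v$, one of these trees is present and consists of large vertices is at most
\[
(2ed)^k\big[\theta_1^{k/2}+(128k^5d^2/N)^{k/8}\big]\le2L^{-k}.
\]
The last inequality holds when $c_1$ is small and $d_0$ is large. By \eqref{eq:trees} and Chernoff's bound, the probability that some connected set containing $x$ has fewer than $k$ vertices and more than $3dk$ outgoing edges is at most $k(ed)^ke^{-dk}\le L^{-k}$.

Suppose that $\Omega$ holds and that none of these exceptional events occurs. If $x$ is not large, \eqref{eq:cluster} is immediate. Otherwise, let $Z$ be the connected component of $x$ among the large vertices. It has fewer than $k$ vertices and at most $3dk$ outgoing edges, each ending at a vertex that is not large. Hence
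\[
\|(H_Z-E)v|_Z\|\le\eta+3dk\cdot d^{-1/2}\cdot8\sqrt{d\eta}\le25dk\sqrt\eta .
\]
On $\Omega$, the eigenvalues of $H_Z$ belong to $\cR_k$, and \eqref{eq:cluster} follows.
\end{proof}

\subsection{Moment computations}
\begin{theorem}\label{thm:mom}
For $q\ge1$, there are constants $d_0$ and $C_q$, depending on $q$ and $\kappa$, such that the following holds when $d\ge d_0$. For every $E\in\cD$, every $\eta\ge1/n$ and every $x$,
\[
\Ex\big[1_\Omega(\im G_{xx}(E+i\eta))^q\big]\le d^{C_q}.
\]
\end{theorem}
\begin{proof}
Let $\omega(\eta)=\eta^{-1}\sum_{|\lambda_\alpha-E|\le\eta}v_\alpha(x)^2$, which is at most $n$. If it is nonzero, let $v$ be the normalized projection of $e_x$ on the span of these eigenvectors. Then $\|(H-E)v\|\le\eta$ and $v(x)^2=\eta\,\omega(\eta)$.

Take $L=d^{16q}$, which is at most $e^{c_1d}$ for large $d$. We apply Theorem~\ref{thm:cluster} at the scale $L^8k^5d^{11}\eta$. By the definition \eqref{eq:D} of $\cD$, for $4\le k\le k_*$,
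\[
\Prob\big(\Omega,\ \omega(\eta)>t_k\big)\le4L^{-k},\qquad t_k=625\,L^8d^{15}k^7\,1600^k .
\]
Since $k_*\ge\log n/(16\log d)$, we have $L^{-k_*}\le n^{-q}$. Therefore
\[
\Ex\big[1_\Omega\,\omega(\eta)^q\big]\le t_4^q+4\sum_{k=4}^{k_*-1}t_{k+1}^qL^{-k}+4n^qL^{-k_*}\le d^{C_q}.
\]
Finally, $\im G_{xx}(E+i\eta)\le4\sum_{j\ge0}2^{-j}\omega(2^j\eta)$, and Minkowski's inequality gives the result after increasing $C_q$.
\end{proof}

\end{document}
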